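# The boundary of the Brownian convex hull: scaling limit, exact smoothness and face numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the microscopic structure of the boundary of the convex hull of Brownian motion, and of centered finite-variance random walks in general position, in every dimension $d\ge2$. Under logarithmic magnification, the normal fan converges to the isotropic STIT tessellation of Nagel and Weiss. We also show that the normal of the Brownian hull has the exact modulus of continuity $\frac{\pi(d-1)}2\frac{\log\log(1/r)}{\log(1/r)}$, and we prove a law of large numbers for all face numbers of the random walk hull.

## 1. Introduction

Fix $d\ge2$ and put $m=d-1$. Let $B$ be standard Brownian motion in $\mathbb R^d$ and $K=\operatorname{conv}B[0,1]$. Let $S_n=X_1+\dots+X_n$, where the $X_i$ are i.i.d., have mean zero and identity covariance, and charge no affine hyperplane. Put $K_N=\operatorname{conv}\{S_0,\dots,S_N\}$. For fixed $u\neq0$, the maximizers
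$$\tau(u)=\arg\max_{t\le1}\langle u,B_t\rangle,\qquad \tau^n(u)=\arg\max_{i\le n}\langle u,S_i\rangle$$
are almost surely unique.

### Previous results

In the plane, Lévy stated that $\partial K$ is $C^1$. Proofs were given by El Bachir [EB] and by Cranston, Hsu and March [CHM]; the latter also ruled out Dini-type moduli for the tangent. Burdzy and San Martin [BS] studied the graph $f$ of the boundary near its lowest point. They showed that $f(x)\log(1/|x|)/|x|$ is unbounded, but is at most $(\pi+o(1))\log\log(1/|x|)$.

Alexander and Eldan [AE] proved that $\partial K$ is $C^1$ in every dimension. Their theorem is qualitative, and I know of no stronger regularity result for $d\ge3$.

For walks, $K_N/\sqrt N$ converges in law to $K$ (see [WX]), but this does not determine the facial structure of $K_N$. Let $f_k$ be the number of $k$-dimensional faces. Following [Ba, BB, VZ], Kabluchko, Vysotsky and Zaporozhets [KVZ] computed its mean exactly and obtained
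$$\mathbb Ef_k(K_N)\sim c_{d,k}(\log N)^{d-1},\qquad c_{d,k}=\frac{2\,k!}{(d-1)!}\left\{{d\atop k+1}\right\},\tag{1}$$
where the braces denote a Stirling number of the second kind. Recent work such as [My] also concerns the mean.

### The limit object

Let $\Lambda$ be the motion-invariant measure on affine hyperplanes of $\mathbb R^m$, normalized by
$$\Lambda(H\text{ separates }x,y)=\lambda(x,y):=|x-y|/\pi .$$
Start with a bounded convex window. Let each cell, independently, be cut in two at rate $\Lambda(dH)$ by hyperplanes $H$ meeting it. A cut affects only its own cell. Nagel and Weiss [NW] showed that these processes are consistent as the window grows. They define the *STIT tessellations* $Y_t$ of $\mathbb R^m$, for $t>0$.

We identify $Y_t$ with the union of its cell boundaries. We write $\rho(x,y)$ for the time at which $x$ and $y$ are separated.

### New results

Fix a unit vector $\mathbf e$ and identify $\mathbf e^\perp$ with $\mathbb R^m$. Put $L=\log N$ and $u_x=\mathbf e+x/L$. Let $\mathcal T_N$ be the set of $x$ for which $\langle u_x,\cdot\rangle$ has more than one maximizer on $K_N$. This is the normal fan of $K_N$, magnified at $\mathbf e$. Put
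$$\rho_N(x,y)=1-\frac{\log\big(1\vee|\tau^N(u_x)-\tau^N(u_y)|\big)}{\log N}.$$

**Theorem 1 (scaling limit).**

(a) $\mathcal T_N\Rightarrow Y_1$ as random closed sets, in the Fell topology.

(b) $\rho_N\Rightarrow\rho\wedge1$ in finite-dimensional distributions.

(c) As $\varepsilon\to0$, in finite-dimensional distributions,
$$\Big(-2\varepsilon\log\big|B_{\tau(\mathbf e+\varepsilon x)}-B_{\tau(\mathbf e+\varepsilon y)}\big|\Big)_{x\ne y}\Rightarrow(\rho(x,y))_{x\ne y}.$$

Since $B_{\tau(u)}$ is the point of $\partial K$ with outer normal $u$, part (c) is the scaling limit of the inverse Gauss map of $K$.

Let $\omega(r)$ be the largest angle between outer normals of $K$ at boundary points at distance at most $r$.

**Theorem 2 (exact smoothness).** Almost surely,
$$\lim_{r\to0}\ \omega(r)\,\frac{\log(1/r)}{\log\log(1/r)}=\frac{\pi(d-1)}2 .$$

The theorem of [AE] is the statement $\omega(r)\to0$. It is not used in the proof of Theorem 2.

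**Theorem 3 (face numbers).** For $0\le k\le d-1$, we have $f_k(K_N)/(\log N)^{d-1}\to c_{d,k}$ in $L^p$ for every $p<\infty$.

To my knowledge, Theorems 1 and 3 are new in every dimension, and Theorem 2 is new for $d\ge3$. I recall refinements of [BS] by Mountford that I could not consult, so I make no priority claim for Theorem 2 in the plane.

To prove Theorem 1, we first show that every subsequential limit is a Markov fragmentation. Baxter's cyclic lemma bounds its splitting rates from above, and a Spitzer-type inequality for convex cones bounds them from below. The two bounds match, and this forces the STIT dynamics.

Constants $c,C$ may depend on the step law and on fixed parameters, but never on $N$ or $\mathbf e$. The proofs use only that $L\sim\log N$.

## 2. Preliminaries

### Basic estimates

**Lemma 1.** Uniformly in unit vectors $u$, $n\ge1$, $y\ge0$ and $a\in\mathbb R$,
$$\mathbb P\big(\langle u,S_n\rangle\in[a,a+y]\big)\le \frac{C(1+y)}{\sqrt n},\qquad \mathbb P\Big(\max_{i\le n}\langle u,S_i\rangle\le y\Big)\le \frac{C(1+y)}{\sqrt n}.$$

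*Proof.* By compactness, there is $c>0$ with $\mathbb P(\langle u,X_1\rangle>c)\ge c$ for all unit $u$. The first bound then follows from the Kolmogorov–Rogozin inequality.

For the second, let $G$ be independent of $S$, with $\mathbb P(G=k)=(1-z)z^k$ and $z=1-1/n$. Put $F_\pm(y)=\mathbb P(\max_{i\le G}\pm\langle u,S_i\rangle\le y)$. Each ladder height exceeds $c$ with probability at least $c$. Decomposing at the last ladder epoch therefore gives
$$F_\pm(y)\le C(1+y)F_\pm(0).$$
Doob's inequality gives $F_\pm(4\sqrt n)\ge1/2$, so $F_\pm(0)\ge c/\sqrt n$. Sparre Andersen's identity gives $F_+(0)F_-(0)=1/n$. Hence $F_+(y)\le C(1+y)/\sqrt n$, and the bound follows because $\mathbb P(G\le n)\ge1/2$. ∎

Put $p_\ell(x,y)=\mathbb P(\langle u_x,S_\ell\rangle\langle u_y,S_\ell\rangle<0)$.

**Lemma 2.** For $a\in\mathbb R^d$ and $\varepsilon>0$,
$$\mathbb P\big(|\langle\mathbf e,a+S_\ell\rangle|\le\varepsilon|a+S_\ell|\big)\le C\big(\varepsilon+\varepsilon|a|\ell^{-1/2}+\ell^{-1/2}\big).\tag{2}$$
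For fixed $x,y$, as $N\to\infty$,
$$\sup_{\ell\ge L^3}|Lp_\ell(x,y)-\lambda(x,y)|\to0,\qquad\sum_{\ell<L^3}\frac{p_\ell(x,y)}\ell\to0.\tag{3}$$

*Proof.* We may assume $\ell\ge2$. Split $S_\ell=S'+S''$ into two independent halves. If $|S'|\ge|S''|$, the event in (2) implies $|\langle\mathbf e,a+S'+S''\rangle|\le\varepsilon(|a|+2|S'|)$. Condition on $S'$ and apply Lemma 1. The other case is symmetric, and (2) follows.

If $a=0$ and we also require $|S_\ell|>h\sqrt\ell$, then the larger half exceeds $h\sqrt\ell/2$ in norm. The same argument gives the bound $C(\varepsilon/h+\ell^{-1/2})$.

By (2), $p_\ell\le C(L^{-1}+\ell^{-1/2})$. Also $p_\ell\to0$ for fixed $\ell$. This proves the second part of (3).

The characteristic function of $X_1$ has modulus less than one away from the origin. By Stone's local limit theorem [St], the probabilities that $S_\ell$ and $B_\ell$ lie in a given unit cube therefore differ by $o(\ell^{-d/2})$, uniformly over cubes. The region
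$$\{z:\langle u_x,z\rangle\langle u_y,z\rangle<0,\ |z|\le h\sqrt\ell\}$$
contains $O_h(\ell^{d/2}/L)$ lattice cubes, and its boundary meets $O_h(\ell^{(d-1)/2})$ of them. So for $\ell\ge L^3$, the probability $p_\ell$ differs from its Gaussian analogue by at most $o_h(1/L)+C/(hL)$. The Gaussian probability is $\angle(u_x,u_y)/\pi\sim\lambda(x,y)/L$. Let $h\to\infty$. ∎

### Two inequalities from cyclic shifts

The first is a form of the classical lemma of [Ba, BB].

**Lemma 3.** (i) Let $F$ be a $k$-dimensional polytope with $0\notin\operatorname{aff}F$. Let $0=i_0<\dots<i_k$ and $\ell_j=i_j-i_{j-1}$. Consider the event that exactly one $w\in\operatorname{aff}F$ is orthogonal to $S_{i_1},\dots,S_{i_k}$, that $w\in F$, and that $\langle w,S_i\rangle\le0$ for all $i\le i_k$. Its probability is at most
$$\prod_{j=1}^k\frac{\mathbb P(S_{\ell_j}^\perp\cap F\ne\emptyset)}{\ell_j}.$$

(ii) For linearly independent $u,v$ and $r>0$,
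$$\mathbb P\big(|\tau^n(u)-\tau^n(v)|\ge r\big)\le\sum_{\ell=1}^n\frac{\min(1,\ell/r)}{\ell}\,\mathbb P\big(\langle u,S_\ell\rangle\langle v,S_\ell\rangle<0\big).$$

*Proof.* (i) Rotate the increments cyclically within each of the $k$ stretches. This preserves the law of the walk and the vector $w$. If the event holds both before and after a nontrivial rotation, then $\langle w,S_i\rangle=0$ at an additional time. The projection of the walk to $\operatorname{span}F$ then has $k+2$ points in a hyperplane, which has probability zero. So at most one of the $\prod\ell_j$ rotated walks satisfies the event, and the bound follows.

(ii) Move $w$ along the segment $[u,v]$. When the maximizer jumps between $i$ and $i+\ell$, the increments between these times satisfy the event in (i), with $k=1$. Deleting them leaves an independent walk whose $w$-maximum is at time $i$. The conditional probabilities of this last event sum to one over $i$.

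The expected number of jumps of size $\ell$ is thus at most $\mathbb P(\langle u,S_\ell\rangle\langle v,S_\ell\rangle<0)/\ell$. A total displacement of at least $r$ forces $\sum_{\text{jumps}}\min(1,\ell/r)\ge1$, so Markov's inequality applies. ∎

The second inequality goes in the opposite direction. Its proof extends Spitzer's argument [Sp] to cones, using the classical counting identity for circular codes [BPR, Ch. 7].

**Lemma 4.** Let $U$ be a finite set of nonzero vectors and $\Gamma=\{y:\langle u,y\rangle<0\ \forall u\in U\}$. Let $G$ be independent of $S$, with $\mathbb P(G=k)=(1-z)z^k$. Then
$$\mathbb P\big(\tau^G(u)\text{ is the same for all }u\in U\big)\le\exp\Big(-\sum_{\ell\ge1}\frac{z^\ell}\ell\,\mathbb P\big(S_\ell\notin\Gamma\cup-\Gamma\big)\Big).$$

*Proof.* Call a finite word of increments *good* if all its nonempty partial sums lie in $\Gamma$. Prefixes and concatenations of good words are good. Let $g_\Gamma(z)=\sum_{n\ge0}z^n\,\mathbb P(X_1\dots X_n\text{ is good})$. Splitting the walk at the common maximizer shows that the probability in question equals $(1-z)g_\Gamma(z)g_{-\Gamma}(z)$.

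A *cut* of a good word of length $n$ is an index $j\in\{0,\dots,n-1\}$ such that the suffix after $j$ is good. A good word with $k$ cuts is, uniquely, a concatenation of $k$ good words with one cut each. Conversely, every such concatenation has exactly $k$ cuts. Hence $g_\Gamma=1/(1-f)$, where $f$ is the generating function of good words with one cut, and
$$\log g_\Gamma(z)=\sum_{k\ge1}\frac{f(z)^k}k=\sum_{n\ge1}z^n\,\mathbb E\Big[\frac{\mathbf 1\{X_1\dots X_n\text{ is good}\}}{\#\text{cuts}}\Big].$$
The rotation of a good word by $j$ is good exactly when $j$ is a cut. So the number of cuts is the number of good rotations. Averaging over rotations, the last expectation equals
$$\tfrac1n\,\mathbb P(\text{some rotation is good})\le\tfrac1n\,\mathbb P(S_n\in\Gamma).$$
Apply this to $\Gamma$ and $-\Gamma$, and use $1-z=\exp(-\sum z^n/n)$. ∎

### Brownian motion near a maximum

Fix a unit vector $u$ and condition on $\tau(u)=t$. By the theorems of Denisov [De] and Imhof [Im], the law of $(B_{t+s}-B_t,\,B_{t-s}-B_t)_{s\le t\wedge(1-t)}$ is absolutely continuous with respect to that of two independent copies of $-R_su+W_s$. Here $R$ is a three-dimensional Bessel process from $0$, and $W$ is an independent Brownian motion in $u^\perp$.

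Blumenthal's law and the standard envelopes for these processes give two facts.

**(B1)** Given $\tau(u)=t$, the germ $\sigma$-field of the increments of $B$ around $t$ is trivial.

**(B2)** For each $\gamma>0$, almost surely, for all $s$ close to $\tau=\tau(u)$,
$$|s-\tau|^{1/2+\gamma}\le\langle u,B_\tau-B_s\rangle\le|B_\tau-B_s|\le|s-\tau|^{1/2-\gamma}.$$

## 3. Independence of scales

Let $n=n_N\to\infty$. For an integer interval $I$, let $S^I$ be the walk formed by the increments in $I$.

A uniformly bounded sequence $Z_N$ of functions of finite walks is *local at $\mathbf e$* if the following holds. Whenever $J_N\subset I_N$, and $J_N/n$ and $I_N/n$ converge to nondegenerate compact intervals,
$$\mathbb P\big(\text{the }\mathbf e\text{-maximizer over }I_N\text{ lies in }J_N,\ \ Z_N(S^{I_N})\ne Z_N(S^{J_N})\big)\to0 .$$

For a finite set $A\subset\mathbb R^m$, any uniformly bounded functions of the differences between the $u_x$-maximizers, $x\in A$, are local. Indeed, by Donsker's theorem, these maximizers divided by $n$ all converge to the same Brownian maximizer, whose law has no atoms.

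Write $Z_N(k)=Z_N(S^{[0,k]})$. Let $\hat S^k\in C([0,1],\mathbb R^d)$ be the diffusively rescaled interpolation of $S^{[0,k]}$.

**Lemma 5.** Let $Z$ be local at $\mathbf e$, let $n'/n$ stay in a compact subset of $(0,\infty)$, and let $\mathcal U$ be a continuity set for Wiener measure. Then
$$\mathbb E\big[Z_N(n');\hat S^{n'}\in\mathcal U\big]=\mathbb EZ_N(n)\,\mathbb P(B\in\mathcal U)+o(1).$$
If $Z'$ is local at $\mathbf e'\ne\mathbf e$, then $\operatorname{Cov}(Z_N(n),Z'_N(n))\to0$.

*Proof.* Passing to subsequences, assume that $n'/n\to a$. Consider the countably many intervals $I\subset[0,\infty)$ with endpoints in $\mathbb Q+a\mathbb Q$. We may assume that the rescaled walk and all the variables $Z_N(S^{\lfloor nI\rfloor})$ converge jointly in law, to $B$ and $Z(I)$. We do the same for $Z'$. By locality, the rounding of endpoints is immaterial.

Let $\tau_I$ be the $\mathbf e$-maximizer of $B$ over $I$. The limit has three properties:

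- If $J\subset I$, then $Z(I)=Z(J)$ almost surely on $\{\tau_I\in J\}$.
- The joint law of $Z(I)$ and the increments of $B$ in $I$ is invariant under rational shifts of $I$.
- The variables and increments attached to non-overlapping intervals are independent.

Thus $F(I)=\mathbb E[Z(I)\mid B]$ depends only on the increments in $I$, and $F(I)=F(J)$ on $\{\tau_I\in J\}$.

Condition on $\tau_I=t$ and let $J$ shrink to $t$. By (B1), $F(I)=\phi_I(\tau_I)$ for a deterministic function $\phi_I$. Since $\tau_I$ has a positive density on $I$, we have $\phi_I=\phi_J$ a.e. on $J$. These functions therefore patch together to one function on $(0,\infty)$. It is invariant under rational shifts, so it is a.e. equal to a constant $c_Z$. Hence $\mathbb E[Z(I)\mid B]=c_Z$ for every $I$, which proves the first claim.

For the second, $\tau(\mathbf e)\ne\tau(\mathbf e')$ almost surely, because $K$ is smooth. Take disjoint $J,J'\subset I=[0,1]$. On the event $\{\tau(\mathbf e)\in J,\ \tau(\mathbf e')\in J'\}$,
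$$\mathbb E[Z(I)Z'(I)\mid B]=\mathbb E[Z(J)Z'(J')\mid B]=c_Zc_{Z'}.$$
Countably many such events cover the probability space up to a null set. ∎

Now let $n^*/n\to\infty$. Divide $[0,n^*]$ into consecutive *blocks* with lengths in $[n,2n]$. Fix a finite set $A\subset\mathbb R^m$ and write $\tau_x=\tau^{n^*}(u_x)$. The first block containing $\tau_x$ is the *winning block* of $x$. Let $\Pi$ be the partition of $A$ by winning block.

**Lemma 6 (branching).** With probability tending to one, $x,y\in A$ are in the same class of $\Pi$ if and only if $|\tau_x-\tau_y|<n$.

Moreover, let $\mathfrak p$ be a partition of $A$. For each class $Q\in\mathfrak p$, let $Z_N^Q$ be uniformly bounded functions of the differences between the $u_x$-maximizers, $x\in Q$. Then
$$\mathbb E\Big[\mathbf 1\{\Pi=\mathfrak p\}\prod_{Q\in\mathfrak p}Z^Q_N(n^*)\Big]=\mathbb P(\Pi=\mathfrak p)\prod_{Q\in\mathfrak p}\mathbb EZ_N^Q(n)+o(1).\tag{4}$$

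*Proof.* For a given $x$, heights are measured in the unit direction $u_x/|u_x|$.

*Step 1: rare events remain rare near a maximum.* Fix $r$. For a run of $r$ consecutive blocks, put $R=1+n^{-1/2}\operatorname{diam}$, where the diameter is that of the walk on the run. As usual for a centered finite-variance walk, truncation and Doob's inequality show that the variables $R^2$ are uniformly integrable.

Suppose the run has $j$ blocks before it and $j'$ after it. If it contains $\tau_x$, then the two outer parts of the walk, viewed from the ends of the run, rise by at most $R\sqrt n$. Given the increments in the run, Lemma 1 bounds the probability of this by $CR^2(1+j)^{-1/2}(1+j')^{-1/2}$. The sum of $(1+j)^{-1/2}(1+j')^{-1/2}$ over the positions of the run is bounded. So if $\mathcal E_j$ depends only on the increments in the $j$th run,
$$\mathbb P(\exists j:\ \mathcal E_j\text{ holds and run }j\text{ contains }\tau_x)\le C\max_j\mathbb E[R_j^2;\mathcal E_j].\tag{5}$$
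The right side is small whenever $\max_j\mathbb P(\mathcal E_j)$ is small.

Take $r=2$. Let $\mathcal E_j$ be the event that the $u_x$- and $u_y$-maximizers over the run are not interior to one common block, or are at least $n$ apart. Donsker's theorem gives $\max_j\mathbb P(\mathcal E_j)\to0$. This proves the first assertion.

*Step 2: the winning block wins by a margin.* The *margin* is the maximum on the winning block minus the maximum on all other blocks. We claim that
$$\lim_{\eta\to0}\limsup_N\mathbb P(\text{margin}\le\eta\sqrt n)=0.\tag{6}$$

Consider two blocks, with $j$ blocks before them, $g\ge3$ between them and $j'$ after them. Let $R,R'$ be the variables of Step 1 for these two blocks. Suppose both blocks come within $\sqrt n$ of the global maximum, and cut the stretch between them into thirds.

The two outer parts of the walk and the two outer thirds, each viewed from the adjacent block, rise by at most $R\sqrt n$ or $R'\sqrt n$. The height gained in the middle third lies in an interval of length $2\sqrt n$ determined by the other increments. By Lemma 1, the probability of all this is at most
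$$C\,\mathbb E[R^2]\,\mathbb E[R'^2]\;g^{-3/2}(1+j)^{-1/2}(1+j')^{-1/2}.$$
Summing over positions and over $g\ge r$ gives $Cr^{-1/2}$.

Near-ties with $g<r$ take place within a run of $r+1$ blocks. Brownian maxima over non-overlapping intervals are almost surely distinct. By Donsker's theorem and (5), the contribution of these near-ties vanishes as $N\to\infty$ and then $\eta\to0$. Letting $r\to\infty$ proves (6).

*Step 3: decoupling.* Fix $\delta>0$. By (6), choose $\eta$ so that, for large $N$, all margins exceed $\eta\sqrt n$ with probability at least $1-\delta$.

Choose finitely many disjoint Wiener continuity sets, called *types*, each of positive measure and of diameter at most $\eta/(6|A|)$. If their total measure is close enough to one, then by (5), for large $N$, all rescaled winning blocks have a type with probability at least $1-\delta$. Fix a representative path in each type. Replacing at most $|A|$ blocks by representatives of their types changes every margin by less than $\eta\sqrt n/2$.

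For a deterministic list of blocks $\mathbf j=(j_x)_{x\in A}$, let $G_{\mathbf j}$ be the following event: the listed blocks have types, and after they are replaced by their representatives, block $j_x$ wins for $x$ with margin greater than $\eta\sqrt n/2$, for every $x$.

On $G_{\mathbf j}$, the true winning blocks are $\mathbf j$. So these events are disjoint. By the preceding choices, their total probability is at least $1-2\delta$.

The event $G_{\mathbf j}$ depends on the listed blocks only through their types. Condition on these types and on all other increments. The listed blocks are then independent, each conditioned only on its type. On $G_{\mathbf j}$, the value of $Z_N^Q$ for the whole walk equals its value for the winning block of the class $Q$. By Lemma 5, the conditional mean of this value is $\mathbb EZ_N^Q(n)+o(1)$, uniformly in $\mathbf j$.

Sum over the lists $\mathbf j$ inducing $\mathfrak p$, and let $\delta\to0$. ∎

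## 4. Proof of Theorem 1

### Subsequential limits are Markov

Put $D=\mathbb Q^m$ and $n_t=\lceil N^{1-t}\rceil$. For rational $0\le s<t\le1$, define a random relation $\Pi^{s,t}_N$ on $D$ by
$$x\sim y\iff|\tau^{n_s}(u_x)-\tau^{n_s}(u_y)|<n_t .$$
The space of relations on $D$ is compact. Pass to a subsequence along which all these relations converge in law, with limit laws $Q^{s,t}$. The limits are laws of partitions. This follows from Lemma 6 when $t<1$, and is trivial when $t=1$.

For finite $A\subset D$, let $P^{s,t}$ be the transition matrix on partitions of $A$ that splits each class independently according to the restriction of $Q^{s,t}$. By (4) and induction on $k$, the sequence $(\Pi_N^{s,t_1},\dots,\Pi_N^{s,t_k})$, restricted to $A$, converges to the Markov chain with transitions $P^{s,t_1},P^{t_1,t_2},\dots$, started from the one-class partition. In particular, $P^{s,t'}=P^{s,t}P^{t,t'}$ for $s<t<t'$.

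### Two matching bounds

Lemma 3(ii) and (3) give
$$Q^{s,t}(x\not\sim y)\le(t-s)\lambda(x,y).\tag{7}$$

For a triple $T\subset D$, let $\sigma(T)$ be the sum of $\lambda$ over its three pairs. A hyperplane that splits a triple separates exactly two of its pairs. Apply Lemma 4 with $U=\{u_x:x\in T\}$ and $z=1-1/N$. Since $G/N$ is tight in $(0,\infty)$, Lemma 5 allows us to replace the length $G$ by $N$. By (3),
$$Q^{0,1}(T\text{ is not split})\le\exp(-\sigma(T)/2).\tag{8}$$

### All splits are by hyperplanes

Write $Q_i=Q^{(i-1)/k,\,i/k}$. The partitions of $D$ with more than one class form a locally compact space, covered by the compact open sets $\{x\not\sim y\}$. By (7), along a subsequence of factorials $k$, the measures $\sum_{i\le tk}Q_i$ converge vaguely on this space for all rational $t\in[0,1]$. The limits $\nu_t$ increase with $t$, and
$$(\nu_t-\nu_s)(x\not\sim y)\le(t-s)\lambda(x,y).\tag{9}$$

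By the Markov property, the left side of (8) equals $\prod_i(1-Q_i(T\text{ is split}))$. Each factor is $1-O(1/k)$, so the product tends to $\exp(-\nu_1(T\text{ is split}))$. Therefore
$$\sigma(T)\le2\nu_1(T\text{ is split})\le2\nu_1(T\text{ is split})+\nu_1(T\text{ is split in three})=\sum_{\{x,y\}\subset T}\nu_1(x\not\sim y)\le\sigma(T).$$
Equality holds throughout, with three consequences.

1. We have $\nu_1(x\not\sim y)=\lambda(x,y)$. By (9), $\nu_t(x\not\sim y)=t\lambda(x,y)$ for every $t$.
2. Almost every partition under $\nu_1$ has exactly two classes.
3. If $y\in[x,z]$, then $\nu_1(\{x,y,z\}\text{ is split})=\lambda(x,z)=\nu_1(x\not\sim z)$. So the classes are almost everywhere closed under rational convex combinations.

Two intersecting rational polytopes share a rational point. The two classes therefore have disjoint convex hulls and are separated by a hyperplane. This hyperplane is unique because $D$ is dense. Let $\mu_t$ be the resulting image of $\nu_t$ on hyperplanes.

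A hyperplane through $x\in\mathbb R^m$ strictly separates two vertices of any rational cube containing $x$ in its interior. By consequence 1, $\mu_t$ is locally finite and $\mu_t(H\ni x)=0$. So the hyperplane almost everywhere determines the partition. By approximation,
$$\mu_t(H\text{ separates }x,y)=t\lambda(x,y)\qquad\text{for all }x,y\in\mathbb R^m.$$

### The splitting measure is $\Lambda$

Let $\pm\theta_H$ be the unit normals of $H$. For $\varphi\in C_c(\mathbb R^m)$ and $v\in\mathbb R^m$,
$$\lim_{\delta\downarrow0}\frac1\delta\int\varphi(x)\,\mu_t(H\text{ separates }x,x+\delta v)\,dx=\int|\langle\theta_H,v\rangle|\Big(\int_H\varphi\Big)\mu_t(dH).$$
The left side is the same for $\mu_t$ and for $t\Lambda$. An even signed measure on the sphere is determined by its cosine transform [Sc, §3.5]. Hence the measure
$$\int\operatorname{vol}_H\otimes(\delta_{\theta_H}+\delta_{-\theta_H})\,\mu_t(dH)$$
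on pairs $(x,\theta)$ is also the same for $\mu_t$ and $t\Lambda$. Weight it by $\exp(-|x|^2)$ and push it forward by $(x,\theta)\mapsto x+\theta^\perp$. The result is $\mu_t$ multiplied by a fixed positive function. Thus $\mu_t=t\Lambda$.

Let $\mathcal L$ be the generator of the STIT process on partitions of $A$. Under $\mathcal L$, each class splits in a given way at a rate equal to the $\Lambda$-measure of the hyperplanes inducing that split.

By (7), $P^{(i-1)/k,i/k}=I+E_i+O(k^{-2})$ with $\|E_i\|\le C/k$, where $E_i$ is the generator with splitting rates $Q_i$. We have shown that $\sum_{sk<i\le tk}E_i\to(t-s)\mathcal L$. Hence
$$P^{s,t}=I+(t-s)\mathcal L+O((t-s)^2).$$
Subdividing $[s,t]$ gives $P^{s,t}=\exp((t-s)\mathcal L)$. The limit does not depend on the subsequence, so the full sequence converges.

### Conclusion

*Part (b).* For $t<1$, we have $\rho_N(x,y)>t$ exactly when $x\sim y$ in $\Pi_N^{0,t}$. This proves (b) at rational points. It extends to all points because $\limsup_N\mathbb P(\tau^N(u_x)\ne\tau^N(u_{x'}))\le\lambda(x,x')$, by Lemma 3(ii) and (3).

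*Part (a).* By Skorokhod's representation, we may assume that $\Pi_N^{0,1}$ converges almost surely to the partition of $D$ by the cells of $Y_1$. If an open ball meets $Y_1$, it contains two rational points in different cells, so it eventually meets $\mathcal T_N$. A compact set missing $Y_1$ is covered by finitely many rational polytopes, each inside one open cell. The open cells of $\mathcal T_N$ are convex, so the compact set eventually misses $\mathcal T_N$. This is Fell convergence.

*Part (c).* Fix $h>0$. Apply (b) with $L=h/\varepsilon$, $N=\lfloor\exp L\rfloor$ and the Gaussian walk $S_i=\sqrt NB_{i/N}$. By (B2) and rotation invariance, $|\tau^N(u)/N-\tau(u)|\le N^{-1/2}$ with probability tending to one, uniformly in $u$. Hence
$$\big(-\varepsilon\log|\tau(\mathbf e+\varepsilon x)-\tau(\mathbf e+\varepsilon y)|\big)\wedge\tfrac h3\ \Rightarrow\ \big(h\rho(hx,hy)\big)\wedge\tfrac h3$$
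in finite-dimensional distributions. By the scaling of $\Lambda$, the process $h\rho(h\cdot,h\cdot)$ has the law of $\rho$. Let $h\to\infty$. Finally, by (B2), the ratio of the logarithm of the spatial distance to the logarithm of the time distance tends to $1/2$ in probability. ∎

## 5. Proof of Theorem 2

Fix $\gamma\in(0,1/4)$. In this section, $L$ runs through the sequence $(1+\gamma)^k$, $k\to\infty$.

### Upper bound

We use the Friedland–Hayman inequality [FH] in the following form. If $1\le p\le3/2$, an open subset of the unit sphere with normalized measure at most $1-p/2$ has first Dirichlet eigenvalue at least $\mu=p(p+d-2)$.

For the cone $\Gamma$ over such a set, this implies
$$\mathbb P_z(B[0,t]\subset\Gamma)\le C_d\,(|z|/\sqrt t)^p.\tag{10}$$
Indeed, spherical Brownian motion has a bounded density at time one. By $L^2$ decay, it stays in the set for time $s$ with probability at most $C_d\exp(-\mu s/2)$. By the skew-product decomposition, the left side of (10) is at most
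$$C_d\,\mathbb E_z\exp\Big(-\frac\mu2\int_0^t\frac{ds}{|B_s|^2}\Big)=C_d\,\mathbb E\big[(|z|/R_t)^p\big].$$
The equality is Girsanov's formula, with $R$ a Bessel process of dimension $d+2p$ started at $|z|$. Comparison with the process started at $0$ gives $\mathbb ER_t^{-p}\le C_dt^{-p/2}$, which proves (10).

Put
$$M=\lceil\exp L\rceil,\qquad\theta=(1+3\gamma)\pi m\frac{\log L}L,\qquad p=1+\frac{(1-\gamma)\theta}\pi .$$
Let $\mathcal F$ be the event that there exist $t\in[0,1]$ and unit vectors $u,v$ at angle $\theta$ such that
$$\langle u,B_s-B_t\rangle\le M^{-1/2}\quad\text{and}\quad\langle v,B_s-B_t\rangle\le M^{-1/2}\qquad\text{for all }s\in[0,1].$$

Fix a small $\eta>0$. Choose $O(\theta^{-m})$ pairs $(u_0,v_0)$ at angle $\theta$, so that every pair at angle $\theta$ is within $\eta\theta$ of one of them. The cone
$$\Gamma_0=\{z:\langle u_0,z\rangle<2\eta\theta|z|,\ \langle v_0,z\rangle<2\eta\theta|z|\}$$
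contains the wedge $\{\langle u,\cdot\rangle<0,\ \langle v,\cdot\rangle<0\}$ of every such nearby pair. Its normalized measure is at most $\frac12-\frac\theta{2\pi}+C\eta\theta$. This is at most $1-p/2$ if $\eta=\eta(\gamma,d)$ is small.

Divide $[0,1]$ into $M$ equal blocks. Suppose $\mathcal F$ occurs with $t$ in block $j$, and put $R=1+\sqrt M\operatorname{diam}B(\text{block }j)$. View the two outer parts of the path from the ends of the block, and translate them to start at $-2RM^{-1/2}u_0$. They then stay in $\Gamma_0$. By independence of increments and (10),
$$\mathbb P(\mathcal F)\le C\theta^{-m}\,\mathbb E[R^{2p}]\sum_{j=1}^Mj^{-p/2}(M+1-j)^{-p/2}\le C\theta^{-m}M^{1-p}\le CL^{-\gamma m}.$$
By Borel–Cantelli, $\mathcal F$ almost surely fails for all large $k$.

Now let $u,v$ be outer unit normals at points $z,z'\in\partial K$ with $|z-z'|\le r$. Let $h_K$ be the support function of $K$. The point $z$ is a convex combination of points $B_t$ with $\langle u,B_t\rangle=h_K(u)$. One of them satisfies $\langle v,B_t\rangle\ge\langle v,z\rangle\ge h_K(v)-r$. For this $t$,
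$$h_K(w)-\langle w,B_t\rangle\le r\qquad\text{for all }w\in[u,v].$$
The body $K$ contains a ball of some radius $\varrho>0$, and so $|w|\operatorname{diam}K\ge\varrho-r$. For small $r$, this gives $|w|\ge\kappa$ with $\kappa=\kappa(K)>0$.

If $\angle(u,v)\ge\theta$ and $r\le\kappa M^{-1/2}$, normalizing a suitable $w$ shows that $\mathcal F$ occurs. Therefore $\omega(\kappa M^{-1/2})\le\theta$ for large $k$. Since $\log(M^{1/2}/\kappa)\sim L/2$ and $\omega$ is monotone, letting $\gamma\to0$ gives the upper bound.

### Lower bound

**Lemma 7.** Let $u,v$ be unit vectors at a sufficiently small angle $\theta>0$. Let $\beta$ be sufficiently large and $\varepsilon\le1/20$. Let $b$ be a Brownian bridge on $[0,1]$ from $0$ to $z$, with $|z|\le\beta$. With probability at least $\exp(-C\beta^2)\,\varepsilon^{\theta/(\pi-\theta)}$, the maxima of $\langle u,b\rangle$ and $\langle v,b\rangle$ both exceed $\beta$ and are attained at times at most $2\varepsilon$ apart. The constant $C$ is absolute.

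*Proof.* Project to the plane spanned by $u$ and $v$. Let $\Gamma=\{\langle u,\cdot\rangle<0,\ \langle v,\cdot\rangle<0\}$ and $p=\pi/(\pi-\theta)$. Let $h=r^p\cos p\phi$, in polar coordinates about the axis of $\Gamma$. This function is positive and harmonic in $\Gamma$ and vanishes on its boundary.

For $\ell\in[1/3,2/3]$, let $\mathcal E$ be the set of paths from $0$ that lie in $\Gamma$ throughout $[\varepsilon,\ell]$. Under the $h$-transform, $|B|$ is a Bessel process of dimension $2+2p$. Hence
$$\mathbb P(B\in\mathcal E,\ |B_\ell|\le\beta)\ge\beta^{-p}\,\mathbb E\big[(h\mathbf 1_\Gamma)(B_\varepsilon)\,\mathbb P^h_{B_\varepsilon}(|B_{\ell-\varepsilon}|\le\beta)\big]\ge c\beta^{-p}\varepsilon^{p/2}.$$
So for some $|y_0|\le\beta$, the bridge of duration $\ell$ ending at $y_0$ lies in $\mathcal E$ with at least this probability. Adding a linear function with values in $\Gamma$ preserves $\mathcal E$. The bound therefore holds for every endpoint in $y_0+\Gamma$, and in particular for every endpoint within $2\beta$ of $-10\beta u$.

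For $t\in2\varepsilon\mathbb Z\cap[1/3,2/3]$, consider the event
$$\{|b_t-10\beta u|\le1\}\cap\{b_s-b_t\in\Gamma\text{ whenever }|s-t|\ge\varepsilon\}.$$
Conditioning on $b_t$ and applying the bound to both sides shows that its probability is at least $\exp(-C\beta^2)\varepsilon^p$. These events are disjoint, there are at least $c/\varepsilon$ of them, and each implies the conclusion. ∎

Now set
$$\theta=(1-2\gamma)\pi m\frac{\log L}L,\qquad M=\lceil\exp(L^{1-\gamma/2})\rceil,\qquad\beta=(\log L)^{1/3},\qquad\varepsilon=\exp(-L).$$
Choose $n\ge cL^{(1-\gamma)m}$ unit vectors $u_i$ with mutual angles at least $L^{\gamma-1}$. Choose unit vectors $v_i$ at angle $\theta$ from $u_i$. Divide $[0,1]$ into $M$ equal blocks.

- Pair $i$ *succeeds* in a block if $\tau(u_i)$ and $\tau(v_i)$ both lie in it and differ by at most $2\varepsilon$.
- A block is *suitable* if it contains both maximizers of one pair, contains no maximizer of any other pair, and the path on it has diameter at most $\beta M^{-1/2}$.

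*There are many suitable blocks.* Apply Lemma 3(ii) to Gaussian walks and pass to the limit. This gives
$$\mathbb P(|\tau(u_i)-\tau(v_i)|>M^{-2})\le C\theta\log M.$$
By the arcsine law, $\tau(u_i)$ is within $M^{-2}$ of a block endpoint with probability at most $CM^{-1/2}$. The proof of (5) shows that the block of $\tau(u_i)$ violates the diameter bound with probability at most $C\exp(-c\beta^2)$.

These three bounds are summable in $k$. By Markov's inequality and Borel–Cantelli, almost surely at least half of the pairs avoid all three events for large $k$.

For large $k$, two path points in one block are within distance $M^{-1/3}$. The upper bound already proved gives $\omega(M^{-1/3})=O(L^{\gamma/2-1}\log L)$, which is less than $L^{\gamma-1}-2\theta$. So maximizers of different pairs lie in different blocks. Thus there are eventually at least $n/2$ suitable blocks.

*Some pair succeeds.* Let $A_j$ be the event that some pair succeeds and that all successes are in block $j$. These events are disjoint.

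Suppose no pair succeeds and block $j$ is suitable, with associated pair $i$. Resample the path in this block as a Brownian bridge with the same endpoints. This preserves Wiener measure. By Lemma 7, with conditional probability at least
$$q=\exp(-C\beta^2)\,\varepsilon^{\theta/(\pi-\theta)}=L^{-(1-2\gamma)m+o(1)},$$
the new block exceeds both old maxima of pair $i$, and pair $i$ succeeds. Every maximizer of another pair either stays where it was or moves into block $j$. So no success is created in any other block. Therefore
$$1\ge\sum_j\mathbb P(A_j)\ge q\,\mathbb E[\#\{\text{suitable blocks}\};\ \text{no pair succeeds}].$$

It follows that the probability of having at least $n/2$ suitable blocks and no success is at most $2/(nq)\le L^{-\gamma m+o(1)}$. This is summable in $k$, so almost surely some pair succeeds for every large $k$.

By the Hölder continuity of $B$, we get $\omega\big(\exp(-(\frac12-\gamma)L)\big)\ge\theta$ for large $k$. Monotonicity of $\omega$ and $\gamma\to0$ give the lower bound. ∎

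## 6. Proof of Theorem 3

Again let $L=\log N$. Put $W=\mathbf e+L^{-1}[-1,1]^m$. Let $V$ be the number of indices $i\le N$ that maximize $\langle w,S_i\rangle$ for some $w\in W$.

**Lemma 8.** Every moment of $V$ is bounded, uniformly in $N\ge3$ and $\mathbf e$.

*Proof.* Put $a_\ell=\ell^{-1}(L^{-1}+\ell^{-1/2})$ for $\ell\ge1$, and $b_n=(1+n)^{-1/2}$. Then $\sum_{\ell\le N}a_\ell\le C$ and $a_\ell\le C/\ell$. Splitting the convolutions at $n/2$ gives
$$(a*b)_n\le Cb_n,\qquad(b*b)_n\le C\qquad(n\le N).\tag{11}$$
If $z^\perp$ meets $W$, then $|\langle\mathbf e,z\rangle|\le\sqrt m\,|z|/L$. By (2), $\mathbb P(S_\ell^\perp\cap W\ne\emptyset)\le C\ell a_\ell$.

Let $A_n$ be the event that the polytope $\{w\in W:\langle w,S_i\rangle\le0\ \forall i\le n\}$ is nonempty. On $A_n$, take a vertex $w$ of this polytope. It lies in the relative interior of a face $F$ of $W$, say of dimension $j$. It is the unique point of $\operatorname{aff}F$ orthogonal to some $j$ of the $S_i$.

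Apply Lemma 3(i) up to the last of these $j$ times, and Lemma 1 after it. Summing over faces and times gives
$$\mathbb P(A_n)\le C\sum_{j=0}^m(a^{*j}*b)_n\le Cb_n\qquad(n\le N).\tag{12}$$
Let $T$ be the first $n$ for which $A_n$ fails. It is a stopping time, so
$$\mathbb E[|S_n|^2;A_n]\le\mathbb E|S_{n\wedge T}|^2=d\sum_{i<n}\mathbb P(A_i)\le C\sqrt n.$$
By Cauchy–Schwarz,
$$\mathbb E[|S_n|;A_n]\le C.\tag{13}$$
The bounds (12) and (13) also hold for the walk $-S$.

Suppose $i_1<\dots<i_r$ are all counted by $V$, and cut the walk at these times. The first piece, viewed backwards, and the last piece satisfy events of the type in (12).

Consider an intermediate piece of length $\ell$. Its first third and its reversed last third also satisfy such events. Its total displacement is orthogonal to some point of $W$, because each of its endpoints is maximal in some direction of $W$. Condition on the outer thirds, apply (2) to the middle third, and then use (12) and (13). The probability of these three requirements is at most
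$$C\ell^{-1}(L^{-1}+\ell^{-1/2})=Ca_\ell.$$
The pieces are independent. By (11),
$$\mathbb E\binom Vr\le C^r\,(b*a^{*(r-1)}*b)_N\le C_r.\qquad\blacksquare$$

For a $k$-face $G$, let $\deg G$ be the number of facets containing it. For a facet $F$, let $\mathbf n_F$ be its outer unit normal. Define
$$\Phi_N(\mathbf e)=\sum_{F:\ \angle(\mathbf n_F,\mathbf e)\le1/(2L)}\ \ \sum_{k\text{-faces }G\subset F}\frac1{\deg G}.$$
A spherical cap of radius $1/(2L)$ has measure asymptotic to a constant times $L^{-m}$. Integrating over the sphere therefore gives
$$\frac{f_k(K_N)}{L^m}=c_N\int \Phi_N(\mathbf e)\,d\mathbf e\tag{14}$$
with bounded deterministic $c_N$. The facets are simplices, so $\Phi_N(\mathbf e)\le2^dV^d$. By Lemma 8, every moment of $\Phi_N(\mathbf e)$ is uniformly bounded.

We claim that each truncation $\Phi_N(\mathbf e)\wedge h$, as a function of the walk, is local at $\mathbf e$ on the scale $n=N$.

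Let $J_N\subset I_N$ have rescaled limits $J\subset I$. By Skorokhod's representation, assume the rescaled walk converges uniformly on compact sets to $B$. It suffices to treat the case in which the $\mathbf e$-maximizer of $B$ over $I$ is interior to $J$. There is then $\delta>0$ such that, for large $N$, every maximizer over $I_N$ in a direction within $\delta$ of $\mathbf e$ lies in $J_N$. So the two hulls have the same facets with normals within $\delta$ of $\mathbf e$.

The two limiting Brownian hulls are smooth. By compactness, in each discrete hull, the largest angle between the normals of two facets sharing a vertex tends to zero. All facets entering the definition of $\Phi_N(\mathbf e)$, including those counted by the degrees, are therefore eventually the same for both hulls. This proves the claim.

Lemma 5 and the moment bounds now give $\operatorname{Cov}(\Phi_N(\mathbf e),\Phi_N(\mathbf e'))\to0$ whenever $\mathbf e\ne\mathbf e'$. By (14) and dominated convergence, $\operatorname{Var}(f_k(K_N)/L^m)\to0$. Together with (1), this gives convergence to $c_{d,k}$ in $L^2$.

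Finally, (14) and Jensen's inequality bound all moments of $f_k(K_N)/L^m$. The convergence therefore holds in every $L^p$. ∎
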